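\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=1.25in]{geometry}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\Lc}{\mathcal{L}}
\newcommand{\Cone}{\mathcal{C}}
\newcommand{\SL}{\mathsf{SL}}
\newcommand{\GL}{\mathsf{GL}}
\newcommand{\Sp}{\mathsf{Sp}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\diag}{\mathrm{diag}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\hm}{h_{\mathrm{mod}}}
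\newcommand{\nm}{\nabla_{\mathrm{mod}}}

\title[Borel Anosov representations and star polygons]{Borel Anosov representations in $\Sp(2n,\R)$\\ and star polygons}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For every closed surface of genus at least two and every $n\geq 3$, we construct representations of the surface group in $\Sp(2n,\R)$ that are Borel Anosov but not Hitchin. They are maximal and strongly irreducible. Hence the Borel Anosov property does not characterize Hitchin representations in any even dimension $d\geq 6$, and Davalo's characterization for $\Sp(4,\R)$ fails in every higher rank. The examples lie on rays of cyclic Higgs bundles whose top differential is shared between two arrows. Near a zero, such a bundle is governed by a symmetric polygon, Gale dual to a star polygon with $2n+2$ vertices and turning number $\Theta$. We prove that a generic ray is eventually Borel Anosov when $\Theta$ is prime to $2n+2$, and that $\Theta$ separates components of the space of Borel Anosov representations.
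\end{abstract}

\maketitle
\tableofcontents
\setcounter{section}{-1}

\section{Introduction}

\subsection{Background}
Let $S$ be a closed oriented surface of genus $g\geq 2$, with fundamental group $\Gamma$. Write $\sigma_1\geq\dots\geq\sigma_d$ for singular values and $|\cdot|$ for a word length. A representation $\rho:\Gamma\to\SL(d,\R)$ is \emph{$j$-Anosov} if there are $C,c>0$ with
\begin{equation}\label{eq:anosov}
\frac{\sigma_j}{\sigma_{j+1}}(\rho(\gamma))\geq C^{-1}e^{c|\gamma|}\qquad\text{for all }\gamma\in\Gamma .
\end{equation}
It is \emph{Borel Anosov} if this holds for every $1\leq j\leq d-1$. The notion is due to Labourie \cite{Lab06}, and its formulation by singular values to \cite{KLP18,BPS19}.

Let $\tau_d$ be the irreducible representation of $\SL(2,\R)$ of dimension $d$. \emph{Hitchin representations} \cite{Hit92} are the continuous deformations of Fuchsian representations composed with $\tau_d$. Labourie proved that they are all Borel Anosov. In odd dimension the converse is false, as Barbot observed for $d=3$ \cite{Bar10}: one can replace $\tau_d$ by $\tau_a\oplus\tau_b$ with $a+b=d$. In even dimension this does not work, since every reducible representation of $\SL(2,\R)$ then has a repeated weight. This leads to the following question, raised by Canary and Tsouvkas; see \cite{CT20,Can,Dav24}.
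\begin{center}
\emph{If $d$ is even, is every Borel Anosov representation $\Gamma\to\SL(d,\R)$ Hitchin?}
\end{center}

Davalo \cite{Dav24} proved that the answer is yes for \emph{maximal} representations in $\Sp(4,\R)$, meaning those with extremal Toledo invariant. In the other direction, Yao and Zhang \cite{YZ26} used deformations of Barbot's representations to obtain non-Hitchin examples in $\SL(3k,\R)$, and thus in the even dimensions divisible by $6$. We know of no earlier example in the other even dimensions, and of none in a symplectic group.

\subsection{Main results}
We answer the question for every even $d\geq 6$. The case $d=4$ is not settled here.

\subsubsection{Non-Hitchin representations}

\begin{theorem}[Borel Anosov but not Hitchin]\label{thm:A}
For every $g\geq 2$ and $n\geq 3$, there is a representation $\Gamma\to\Sp(2n,\R)\subset\SL(2n,\R)$ that is Borel Anosov, maximal, strongly irreducible, and not Hitchin.
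\end{theorem}

Together with \cite{Dav24}, this settles the question for maximal representations in all ranks.

\begin{corollary}[The maximal case]
All maximal Borel Anosov representations $\Gamma\to\Sp(2n,\R)$ are Hitchin if and only if $n\leq 2$.
\end{corollary}

\subsubsection{Higgs bundles and the turning number}\label{sec:family}
The representations are given by explicit holomorphic data. Fix $n\geq3$ and positive \emph{even} integers $a,b$ with $a+b=2n$. Throughout,
\[ d=2n,\qquad N=d+2,\qquad \Theta=a+1,\qquad \theta=\pi\Theta/N .\]
Give $S$ a complex structure $X$, with canonical bundle $\K$ and a square root $\K^{1/2}$. Let $\I$ be a line bundle with a trivialization of $\I^2$. Define $\E=\Lc_1\oplus\dots\oplus\Lc_d$ by
\[ \Lc_k=\K^{\frac{a+1}{2}-k}\quad(1\leq k\leq a),\qquad \Lc_{a+k}=\I\otimes\K^{\frac{b+1}{2}-k}\quad(1\leq k\leq b). \]
For $\beta\in H^0(X,\K^n\otimes\I)$ and $t>0$, let $\phi_t$ be the cyclic Higgs field
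\begin{equation}\label{eq:higgs}
\Lc_1\xrightarrow{1}\cdots\xrightarrow{1}\Lc_a\xrightarrow{t^n\beta}\Lc_{a+1}\xrightarrow{1}\cdots\xrightarrow{1}\Lc_d\xrightarrow{t^n\beta}\Lc_1 ,
\end{equation}
and let $\rho_t$ be the representation associated to $(\E,\phi_t)$.

The differential $\beta$ defines a flat metric $|\beta|^{2/n}$ with cone points at its zeros. We call $\beta$ \textbf{generic} if its zeros are simple and $\beta^2$ is not real on the tangent vector of any saddle connection. Generic differentials exist. Indeed, $\K^n\otimes\I$ is very ample, so it has a section with simple zeros. This section has countably many saddle connections, so it becomes generic after multiplication by almost any unit complex number.

We shall attach to each zero of $\beta$ an $N$-gon in projective $(d-1)$-space. It is Gale dual to the star polygon $l\mapsto[\cos l\theta:\sin l\theta]$, which turns $\Theta$ times around $\R\mathbb{P}^1$. We therefore call $\Theta$ the \textbf{turning number}.

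\begin{theorem}[Turning number to Anosov property]\label{thm:B}
Let $\beta$ be generic and $1\leq j\leq d-1$. If $N$ does not divide $(j+1)\Theta$, then $\rho_t$ is $j$-Anosov for all sufficiently large $t$. In particular, if $\gcd(\Theta,N)=1$, there is $t_0$ such that $\rho_t$ is Borel Anosov for all $t\geq t_0$.
\end{theorem}

The coprimality condition says that the vertices of the star polygon are distinct. It holds for $(a,b)=(n-1,n+1)$ when $n$ is odd, and for $(a,b)=(n-2,n+2)$ when $n$ is even. At $t=0$ the ray starts from a twist of $\tau_a\oplus\tau_b$, which is not Borel Anosov. For $n=2$ the only choice would be $\Theta=3$ and $N=6$, where the condition fails, in agreement with Davalo's theorem.

\subsubsection{Connected components}
The turning number can be recovered from the representation, up to $\Theta\leftrightarrow N-\Theta$.

\begin{theorem}[Signs of eigenvalues]\label{thm:C}
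Let $\beta$ be generic, $\gcd(\Theta,N)=1$ and $t\geq t_0$. Let $\chi:\Gamma\to\{\pm1\}$ be the holonomy of $\I$, and let $\gamma\neq1$. If $\chi(\gamma)=1$, all eigenvalues of $\rho_t(\gamma)$ have the same sign. If $\chi(\gamma)=-1$, then $a$ of them have one sign and $b$ have the other.
\end{theorem}

\begin{corollary}[Counting components]\label{cor:count}
Let $n\geq3$ and let $\varphi$ be Euler's totient function. The space of Borel Anosov representations $\Gamma\to\SL(2n,\R)$ has at least $\varphi(2n+2)/2$ connected components, no two of which are related by conjugation in $\GL(2n,\R)$, automorphisms of $\Gamma$, and twists by characters $\Gamma\to\{\pm1\}$.
\end{corollary}

\subsection{Techniques and related work}
Our starting point is an idea of Evans and Moriani \cite{EM26}. They study cyclic $\Sp(4,\R)$-Higgs bundles on the plane whose quartic differential is factored between two arrows. The way the zeros are shared between the factors determines a turning invariant of an asymptotic polygon, and the Hitchin case is the extremal one. They compute the invariant on monomials, whose polygons are symmetric, from the action of a rotation at the origin. We apply this idea in rank $2n$, and use the symmetric polygons with non-extremal turning as local models on a closed surface. For $n=2$, our model is the Higgs bundle of their symmetric hexagon with $\Theta=3$.

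Polygons first appeared in this role for affine spheres \cite{DW15}. Their description by decaying solutions goes back to Sibuya \cite{Sib75}; see \cite{DH26} for the link with Gale duality. The Stokes data of monomial cyclic Higgs bundles are known from the theory of the tt*-Toda equations \cite{GIL15,Moc14}. We derive the few values we need directly.

Collier and Li \cite{CL17} described cyclic rays away from the zeros. Loftin, Tamburelli and Wolf \cite{LTW22}, and later Ma \cite{Ma26}, computed the holonomy of a fixed curve along Hitchin rays in rank two, by cutting a flat geodesic at the zeros and inserting polygonal models. We borrow this decomposition. The Anosov property, however, concerns all curves at a fixed $t$. The difficulty is that a geodesic can travel arbitrarily far in a direction where two growth rates almost agree, so that the abelian approximation gives no gap. We get the gap from the zeros that the geodesic narrowly misses. Zeros on its left contribute triangular matrices of one kind, and zeros on its right contribute matrices of the opposite kind. The symmetry of the polygon makes all these contributions have the same sign. Their product is then a positive matrix, which contracts a cone.

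Anosov representations have been obtained from cyclic Higgs bundles before, in rank two and by pointwise differential inequalities \cite{Fil21,Zha24,BD25}. In particular, the analogue of \eqref{eq:higgs} with $(a,b)=(1,2)$ is the family that Bronstein and Davalo \cite{BD25} proved to be Borel Anosov in $\SL(3,\R)$.

\section*{Organization of the paper}
\begin{itemize}
\item Section \ref{sec:prelim} states the results we quote and proves a recurrence lemma for flat surfaces.
\item Section \ref{sec:higgs} gives the basic properties of $\rho_t$ and compares its flat connection with two models.
\item Section \ref{sec:polygons} computes the polygon attached to a zero.
\item Section \ref{sec:proofs} builds the invariant cones and proves Theorems \ref{thm:A}, \ref{thm:B} and \ref{thm:C}.
\end{itemize}

\section{Preliminaries}\label{sec:prelim}

\subsection{Invariant cones}
We shall verify \eqref{eq:anosov} with the following classical criterion.

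\begin{theorem}[Cone criterion {\cite[Theorem B]{BG09}}]\label{thm:cone}
Let $\Cone$ be a compact convex set with nonempty interior in an affine chart of $\mathbb{P}(\R^D)$. Let $\mathcal{T}\subset\GL(D,\R)$ be a compact set whose elements map $\Cone$ into its interior. Then there are $C,c>0$ such that $(\sigma_1/\sigma_2)(T_m\cdots T_1)\geq C^{-1}e^{cm}$ for all $T_1,\dots,T_m\in\mathcal{T}$.
\end{theorem}

\subsection{Compatible harmonic metrics}
A \emph{symmetric Higgs bundle} $(\E,\phi,Q)$ is a Higgs bundle with a nondegenerate holomorphic symmetric pairing $Q$ for which $\phi$ is self-adjoint. A hermitian metric $h$ is \emph{compatible} if $h(u,v)=Q(u,\kappa v)$ for an antilinear involution $\kappa$. It is \emph{harmonic} if $\nabla=\nabla_h+\phi+\phi^{*h}$ is flat, where $\nabla_h$ is the Chern connection. When both hold, $\nabla$ preserves the real subbundle fixed by $\kappa$. Put $\zeta=e^{2\pi i/d}$.

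\begin{theorem}[Analytic input]\label{thm:input}
Let $(\E,\phi,Q)$ be a symmetric Higgs bundle of rank $d$ on a connected Riemann surface.
\begin{enumerate}[label=(\roman*)]
\item \cite{LM23} If $\phi$ has distinct eigenvalues at some point, a compatible harmonic metric exists.
\item \cite[Lemma 3.1]{Sim88} If $h,h'$ are harmonic and $s=h^{-1}h'$, then $\tr\, s$ is subharmonic. If $\tr\,s$ is constant, then $s$ commutes with $\phi$.
\item \cite[\S3]{MS23} There are $R_0,C,c>0$, depending only on $d$, with the following property. Suppose that the surface is a disk $\{|w|<R\}$ with $R\geq R_0$, and that $\phi=\diag(\zeta^{-l})\,\dd w$ in a $Q$-orthonormal holomorphic frame. In this frame, every compatible harmonic metric satisfies $|h-\id|+|\partial_wh|\leq Ce^{-cR}$ at $w=0$.
\end{enumerate}
\end{theorem}

Part (iii) is the estimate of Mochizuki and Szab\'o on the unit disk with large parameter $R$, after rescaling. If the metrics in (ii) are both compatible, then $s$ is $Q$-orthogonal with positive eigenvalues. Hence $\det s=1$ and $\tr\,s\geq d$, with equality only for $s=\id$.

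\subsection{Flat geometry}\label{sec:flat}
From now on $\beta$ is generic. Away from its zeros, a \emph{natural coordinate} is a local coordinate $w$ with $\dd w^d=\beta^2$. Lengths on $X$ are measured with $|\dd w|$. Each zero has cone angle $2\pi N/d=2\pi+4\pi/d$. The universal cover is therefore CAT(0), and a geodesic through a zero makes an angle at least $\pi$ on both sides. A geodesic arc is \emph{straight} if its interior contains no zero.

A \emph{wall} is a tangent direction on which $\beta^2$ is real. In a natural coordinate, walls have argument in $(\pi/d)\Z$. A geodesic arc is \emph{regular} if it is nowhere tangent to a wall. By genericity, all saddle connections are regular.

\begin{lemma}[Zeros on both sides]\label{lem:recurrence}
For every small $\varepsilon>0$ there are $L,\eta_0>0$ as follows. A straight arc of length $L$ that makes an angle at most $\eta_0$ with a wall passes within $\varepsilon$ of a zero on its left, and within $\varepsilon$ of a zero on its right.
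\end{lemma}

\begin{proof}
Pass to a connected finite branched cover on which $\dd w$ is single-valued, and mark the preimages of the zeros. This is a compact translation surface. Fix one of its finitely many wall directions. It has no saddle connection, so every infinite half-leaf in this direction is dense \cite[Theorem 1.8]{MT02}.

Let $J$ be an open segment of length $\varepsilon/2$, perpendicular to this direction, whose left endpoint is marked. Suppose there are straight arcs missing $J$ whose lengths tend to infinity and whose directions tend to the chosen one. A subsequence, centered at midpoints, converges to a bi-infinite path in that direction. This path passes through a marked point at most once, as there is no saddle connection. So it contains an infinite half-leaf, and crosses $J$ transversally. Then so do the approximating arcs, a contradiction. The same argument applies when the right endpoint of $J$ is marked.
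\end{proof}

Fix $r>0$ such that the disks of radius $5r$ about the zeros are embedded and disjoint. A \emph{checkpoint} is a point at distance at least $2r$ from every zero. A geodesic meets the $2r$-disks in intervals of length at most $4r$, separated by intervals of length at least $6r$. Hence every geodesic arc of length $6r$ contains a subarc of length $r$ consisting of checkpoints.

\section{Cyclic Higgs bundles}\label{sec:higgs}

This section establishes all the properties in Theorem \ref{thm:A} except the Anosov property. It then approximates the flat connection by a diagonal one away from the zeros, and by a monomial model near them.

\subsection{The symplectic structure}
The line bundles $\Lc_k$ and $\Lc_{a+1-k}$ are dual, with indices modulo $d$. These dualities define a symmetric pairing $Q$ for which $\phi_t$ is self-adjoint. Let $U$ be the automorphism of $\E$ acting on $\Lc_k$ by
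\[ \exp(2\pi i\,n_k/d),\qquad n_k=k-\tfrac{a+1}{2}. \]
Then $U$ preserves $Q$, and we have $U\phi_tU^{-1}=\zeta\phi_t$ and $U^d=-\id$.

\begin{proposition}[Basic properties]\label{prop:basic}
For $t>0$, the bundle $(\E,\phi_t,Q)$ has a unique compatible harmonic metric $h_t$, and it is diagonal. The holonomy $\rho_t$ of its flat connection $\nabla_t$ is a maximal representation in $\Sp(2n,\R)$ and is not Hitchin. If $a\neq b$, it is strongly irreducible.
\end{proposition}

\begin{proof}
The characteristic polynomial of $\phi_t$ is $x^d-t^d\beta^2$, so a compatible harmonic metric exists by Theorem \ref{thm:input}(i). Given two of them, $\tr\,s$ is subharmonic on $X$, hence constant. So $s$ preserves the eigenlines of $\phi_t$. These are not $Q$-isotropic, and $s$ is positive and orthogonal, so $s=\id$. The metric $U^*h_t$ is again compatible and harmonic, so it equals $h_t$. As $U$ has distinct eigenvalues, $h_t$ is diagonal.

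The form $Q(U^n\cdot,\cdot)$ is skew and real. It is $\nabla_t$-parallel because $U^n$ anticommutes with $\phi_t$. Thus $(\E,\phi_t)$ is an $\Sp(2n,\R)$-Higgs bundle $\mathcal{V}\oplus\mathcal{V}^*$, with $\mathcal{V}=\Lc_1\oplus\Lc_3\oplus\dots\oplus\Lc_{d-1}$. Since $a$ and $d$ are even, the component $\mathcal{V}\to\mathcal{V}^*\otimes\K$ of $\phi_t$ is an isomorphism. The Toledo invariant $\deg\mathcal{V}$ therefore has the maximal value $n(g-1)$; see \cite{GGM13}.

The Higgs field of a Hitchin representation is a regular endomorphism at every point \cite{Hit92}. At a zero of $\beta$, however, $\phi_t$ is nilpotent with two Jordan blocks, of sizes $a$ and $b$. So $\rho_t$ is not Hitchin.

If a finite-index subgroup acts reducibly, then the Higgs bundle splits on a finite cover. Near a zero, its characteristic polynomial is $(x^n-z)(x^n+z)$ in a suitable coordinate, so the summands have characteristic polynomials $x^n\mp z$. Their determinants vanish simply, so each has one Jordan block at $z=0$. This forces $a=b=n$.
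\end{proof}

\subsection{Eigenframes and weights}\label{sec:weights}
In what follows, $C$ and $c$ are positive constants independent of $t$, which may change from line to line. Factors polynomial in $t$ are absorbed by decreasing $c$.

Let $w$ be a natural coordinate, and write $\beta=\dd w^n\otimes\iota$, so that $\iota^2=1$. Trivialize each $\Lc_k$ by the appropriate power of $t\,\dd w$, times $\iota$ if $k>a$. Let $e_0$ be the sum of these $d$ sections divided by $\sqrt d$, and put $e_l=U^le_0$ for $l\in\Z$. Then
\[ \phi_te_l=t\zeta^{-l}\dd w\; e_l,\qquad Q(e_l,e_l)=1,\qquad e_{l+d}=-e_l . \]
The sequence $(e_l)$ is independent of all choices, up to a shift of $l$. In particular, the relative sign of $e_l$ and $e_{l+1}$ is defined on the whole surface minus the zeros. The volume element $\vol=e_{l+1}\wedge\dots\wedge e_{l+d}$ is flat and independent of $l$.

Fix $1\leq j\leq d-1$, and write $\langle u,v\rangle=\mathrm{Re}(\bar uv)$. The \textbf{weight} of a basis vector $e_{l_1}\wedge\dots\wedge e_{l_j}$ of $\Lambda^j\E$ is the tangent vector $p=-2(\zeta^{l_1}+\dots+\zeta^{l_j})$. Theorem \ref{thm:input}(iii), applied in the coordinate $tw$, shows that at distance at least $r$ from the zeros
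\begin{equation}\label{eq:diagonal}
h_t=\id+O(e^{-ct}),\qquad \nabla_t=\dd-t\,\diag\big(\langle p,\dd w\rangle\big)+O(e^{-ct})\quad\text{on }\Lambda^j\E .
\end{equation}
The basis vectors that matter are the consecutive ones,
\[ E_l=e_{l+1}\wedge\dots\wedge e_{l+j} .\]
Let $p_l$ be the weight of $E_l$. These weights form a regular $d$-gon with $|p_{l+1}-p_l|\leq4$, and $-p_l$ has argument
\[ \psi_l=\tfrac{2\pi}{d}\big(l+\tfrac{j+1}{2}\big). \]

Let $v$ be a unit vector that is not in a wall. Sorting the numbers $\langle-\zeta^k,v\rangle$ shows that the two largest values of $\langle p,v\rangle$ are attained at the two vertices of this $d$-gon nearest to $v$. We call their indices \textbf{leading} and \textbf{second}. They are adjacent, and make angles less than $\pi/d$ and $2\pi/d$ with $v$. The \textbf{gap} of $v$ is the difference of the two values. It is positive, and it is small only when $v$ is close to a wall.

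For any unit vector $v$, no three of the numbers $\langle-\zeta^k,v\rangle$ coincide, so at most two basis vectors attain the largest value. By compactness, \emph{all other values are below the largest by a uniform positive amount}. For an arc $\alpha$, put
\[ \ell(\alpha)=\int_\alpha\max_p\,\langle p,\dot\alpha\rangle . \]

\subsection{The monomial model}
The \emph{model} is the bundle \eqref{eq:higgs} over $\C$, with $\I$ trivial, $t=1$ and $\beta=z\,\dd z^n$. On the universal cover of $\C^*$ we use the natural coordinate $w=\frac dNz^{N/d}$, with $\arg w\in\R$.

\begin{lemma}[The model metric]\label{lem:model}
The model has a unique compatible harmonic metric $\hm$, and it is diagonal. For $|w|\geq R_0$,
\begin{equation}\label{eq:modeldiag}
\hm=\id+O(e^{-c|w|}),\qquad \nm=\dd-\diag\big(\langle p,\dd w\rangle\big)+O(e^{-c|w|})|\dd w| .
\end{equation}
Parallel transport on $\Lambda^j\E$ along any geodesic arc $\alpha$ has norm at most $Ce^{\ell(\alpha)}$.
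\end{lemma}

\begin{proof}
Existence and \eqref{eq:modeldiag} follow from Theorem \ref{thm:input}(i) and (iii). For two such metrics, $\tr\,s$ is subharmonic and tends to $d$ at infinity, so $s=\id$. Invariance under $U$ then shows that $\hm$ is diagonal.

The logarithmic derivative of the norm of a flat section is at most the top eigenvalue of $-(\phi+\phi^*)(\dot\alpha)$ on $\Lambda^j\E$. For $|w|\geq R_0$, this is $\max_p\langle p,\dot\alpha\rangle+O(e^{-c|w|})$, and the error has bounded integral along geodesics. The part of a geodesic in $\{|w|\leq R_0\}$ has bounded length for $|\dd z|$, so it contributes a bounded factor.
\end{proof}

Near each zero on $X$, there is a coordinate $z$ in which $t^n\beta=z\,\dd z^n$. It identifies the $5r$-disk with $\{|w|<5tr\}$, and identifies $(\E,\phi_t,Q,U)$ with the model. The model is the same at every zero.

\begin{lemma}[Comparison near a zero]\label{lem:compare}
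Let $\alpha$ be a geodesic arc in the closed $r$-disk about a zero. On $\Lambda^j\E$, the parallel transports of $\nabla_t$ and $\nm$ along $\alpha$ differ by $O(e^{t\ell(\alpha)-ct})$.
\end{lemma}

\begin{proof}
Put $s=\hm^{-1}h_t$. By \eqref{eq:diagonal} and \eqref{eq:modeldiag}, we have $\tr\,s\leq d+O(e^{-ct})$ on the circle of radius $2r$, and hence inside it. As $\det s=1$, this gives $s=\diag(e^{u_k})$ with $u_k=O(e^{-ct})$.

Use a holomorphic coordinate on $X$ that does not depend on $t$. The $\hm$-norm of $\phi_t$ is then $O(t)$. Subtracting Hitchin's equations for the two diagonal metrics gives $\partial\bar\partial u_k=O(t^2e^{-ct})$. The interior gradient estimate gives $\dd u_k=O(e^{-ct})$ on the $r$-disk. Hence $\nabla_t-\nm=O(e^{-ct})$ there. The arc $\alpha$ has bounded length in this coordinate. Variation of constants and Gronwall's inequality, with the bound of Lemma \ref{lem:model} on each subarc, finish the proof.
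\end{proof}

\section{Polygons}\label{sec:polygons}

This section concerns only the model. We define its polygon through decaying flat sections, determine it from a rotation as in \cite{EM26}, and compute the minors that will govern parallel transport past a zero.

\subsection{Vertices}

\begin{lemma}[Decaying sections]\label{lem:decay}
For each $l\in\Z$, there is a unique flat section $V_l$ of $\Lambda^j\E$ such that $e^{-\langle p_l,w\rangle}V_l\to E_l$ along the ray $\arg w=\psi_l$. It satisfies
\begin{equation}\label{eq:decay}
V_l=e^{\langle p_l,w\rangle}\big(E_l+O(e^{-c|w|})\big)\qquad\text{as }|w|\to\infty\text{ with }|\arg w-\psi_l|\leq\pi-\pi/d .
\end{equation}
\end{lemma}

\begin{proof}
Put $u=e^{i\psi_l}$. For $w$ in the sector, the half-line $w+su$, $s\geq0$, satisfies $|w+su|\geq c(|w|+s)$. Along it, a section $V$ is flat exactly when $y=e^{-\langle p_l,w+su\rangle}V$ solves $y'=(P+B)y$. Here $P=\diag(\langle p-p_l,u\rangle)$ is nonnegative with kernel spanned by $E_l$, and $\int_0^\infty|B|=O(e^{-c|w|})$ by \eqref{eq:modeldiag}. The solutions tending to $E_l$ are the bounded solutions of
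\[ y(s)=E_l-\int_s^\infty e^{-(s'-s)P}B(s')y(s')\,\dd s' . \]
For large $|w|$ this equation has exactly one, and it satisfies $y(0)=E_l+O(e^{-c|w|})$.

It remains to see that different half-lines give the same flat section on $\C$. Two of them stay at bounded distance. Far out, transport from one to the other is diagonal up to $o(1)$, by \eqref{eq:modeldiag}. So the limit condition on one half-line implies the limit condition on the other.
\end{proof}

For $j=1$, write $v_l$ for the section asymptotic to a multiple of $e_l$. Its central ray is $\arg w=2\pi l/d$. The lines $[v_l]$ are the vertices of the \textbf{polygon} of the model.

For any $j\leq d$, the ray $\arg w=\psi_l$ lies in the sectors of all of $v_{l+1},\dots,v_{l+j}$. Evaluating along this ray gives
\begin{equation}\label{eq:wedge}
V_l=v_{l+1}\wedge\dots\wedge v_{l+j},\qquad v_{l+1}\wedge\dots\wedge v_{l+d}=\vol .
\end{equation}

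\subsection{Symmetry}

\begin{proposition}[Vanishing orders to turning number]\label{prop:symmetric}
There is a linear map $R$ of the space of flat sections with $Rv_l=v_{l+1}$ for all $l$. Its eigenvalues are the $N$-th roots of $-1$ other than $e^{\pm i\theta}$. In particular, $v_{l+N}=-v_l$.
\end{proposition}

\begin{proof}
Let $f_k$ be the power of $\dd z$ that trivializes $\Lc_k$. Put $\delta_k=0$ for $k\leq a$ and $\delta_k=1$ for $k>a$. Since $\dd w=z^{2/d}\dd z$,
\[ e_l=\frac{1}{\sqrt d}\sum_{k=1}^d e^{2\pi i\,ln_k/d}\,z^{\delta_k-2n_k/d}f_k . \]
Let $\omega=e^{2\pi i/N}$, and let $D$ act on $f_k$ by $\exp(2\pi i(n_k+\delta_k)/N)$. In the frame $(f_k)$, define $(Rv)(z)=Dv(\omega^{-1}z)$. The identity $\frac1N+\frac{2}{dN}=\frac1d$ gives $Re_l=e_{l+1}$. Moreover, $z\mapsto\omega z$ multiplies $w$ by $\zeta$. So $R$ preserves $Q$ and the Higgs field. By the uniqueness in Lemma \ref{lem:model}, it preserves $\nm$. By the uniqueness in Lemma \ref{lem:decay}, it sends $v_l$ to $v_{l+1}$.

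Evaluation at $z=0$ conjugates $R$ to $D$. The numbers $n_k+\delta_k$ are half-integers, and represent every half-integer class modulo $N$ except $\pm\frac{a+1}{2}$. This gives the eigenvalues.
\end{proof}

It follows that the linear relations among $v_1,\dots,v_N$ are spanned by $\sum_l\cos(l\theta)v_l=0$ and $\sum_l\sin(l\theta)v_l=0$. This is the Gale duality mentioned in the introduction.

\subsection{Minors}
Put $W_l=v_{l+j+1}\wedge\dots\wedge v_{l+d}$ and $E_l^*=e_{l+j+1}\wedge\dots\wedge e_{l+d}$. The functional $x\mapsto(x\wedge E_l^*)/\vol$ is the $E_l$-coordinate on $\Lambda^j\E$. Lemma \ref{lem:decay} for $\Lambda^{d-j}\E$ gives
\begin{equation}\label{eq:dualdecay}
W_l=e^{-\langle p_l,w\rangle}\big(E_l^*+O(e^{-c|w|})\big)\qquad\text{for }|\arg w-\psi_l-\pi|\leq\pi-\pi/d .
\end{equation}
Since $\det R=1$, we can define numbers $\Delta_j(s)$, independent of $l$, by
\[ V_l\wedge W_{l+s}=\Delta_j(s)\,\vol . \]

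\begin{proposition}[The minors]\label{prop:minors}
We have $\Delta_j(s)=0$ for $s\in\{-2,-1,3,4\}$, and
\[ \Delta_j(0)=\Delta_j(2)=1,\qquad \Delta_j(1)=(-1)^j\,\frac{\sin((j+1)\theta)}{\sin\theta} . \]
\end{proposition}

\begin{proof}
By definition, $\Delta_j(s)=\det(v_1,\dots,v_j,v_{j+1+s},\dots,v_{d+s})$. For $s=-2,-1$, the vector $v_j$ occurs twice. For $s=3,4$, both $v_1$ and $v_{N+1}=-v_1$ occur. The value at $s=0$ is \eqref{eq:wedge}. For $s=2$, replace $v_k$ by $-v_{k+N}$ for $k\leq j$ and move these vectors to the end. We obtain $d$ consecutive vectors, and the sign $(-1)^{j+j(d-j)}=1$.

For $s=1$, apply the Cayley--Hamilton theorem to $v_{d+1}=R^dv_1$. It shows that $\Delta_j(1)$ is the elementary symmetric function of degree $d-j$ in the eigenvalues of $R$. These come in inverse pairs, so we may use degree $j$ instead. By Proposition \ref{prop:symmetric},
\[ \det(1-xR)=\frac{1+x^N}{1-2x\cos\theta+x^2}=\sum_{k=0}^d\frac{\sin((k+1)\theta)}{\sin\theta}\,x^k , \]
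and the formula follows.
\end{proof}

Thus $\Delta_j(1)\neq0$ exactly when $N$ does not divide $(j+1)\Theta$. We assume this from now on, and put
\[ \epsilon_j=\mathrm{sign}\,\Delta_j(1),\qquad \mu=\min(1,|\Delta_j(1)|). \]
The proof of Theorem \ref{thm:B} uses only the following consequence of Proposition \ref{prop:minors}:
\begin{equation}\label{eq:signs}
\epsilon_j^{\,s}\Delta_j(s)\geq0\quad(-2\leq s\leq4),\qquad \epsilon_j^{\,s}\Delta_j(s)\geq\mu\quad(0\leq s\leq2).
\end{equation}

\section{From polygons to Anosov representations}\label{sec:proofs}

We now prove the main results. We first show that transport along a regular arc of bounded length is exponentially close to a nonnegative $2\times2$ matrix. We then find a cone that is contracted along all such arcs of a suitable length.

\subsection{Crossing a disk}

\begin{definition}[Adapted frames]
Consider a point of a regular arc at distance at least $r$ from the zeros. Let $l$ and $l\pm1$ be the leading and second indices of its tangent vector. An \textbf{adapted frame} of $\Lambda^j\E$ consists of $E_l$, then $\epsilon_jE_{l\pm1}$, then the remaining basis vectors.

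For a regular arc $\alpha$ between two such points, $T(\alpha)$ denotes the matrix of $\nabla_t$-parallel transport in adapted frames, divided by $e^{t\ell(\alpha)}$.
\end{definition}

The first two vectors of an adapted frame are well defined up to a common sign. By \eqref{eq:diagonal}, replacing each frame vector $x$ by its real part $\frac12(x+\kappa x)$ changes it by $O(e^{-ct})$. We make this replacement. It does not affect the estimates below, and it makes $T(\alpha)$ a real matrix.

Suppose that $\alpha$ avoids the open $r$-disks, has length $\lambda\geq r$, and has gap $\eta$. If $\lambda$ is bounded, then \eqref{eq:diagonal} and the end of \S\ref{sec:weights} give
\begin{equation}\label{eq:free}
T(\alpha)=\pm\,\diag(1,e^{-t\eta\lambda},0,\dots,0)+O(e^{-ct}).
\end{equation}

\begin{lemma}[Crossing a disk]\label{lem:cross}
Let $\alpha$ be a regular arc crossing the closed $r$-disk about a zero from boundary to boundary. Then $T(\alpha)$ is bounded, and its upper left $2\times2$ block is $\pm A+O(e^{-ct})$, where $A$ has nonnegative entries and $A_{11}\geq\mu$. If $\alpha$ is straight, with length $\lambda$ and gap $\eta$, then moreover:
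\begin{enumerate}[label=(\roman*)]
\item The diagonal entries of $A$ are $1$ and $e^{-t\eta\lambda}$.
\item If $\alpha$ passes within $\varepsilon$ of the zero, one off-diagonal entry of $A$ is at least $\mu e^{-t(\eta\lambda+4\varepsilon)}$. It is the entry from the lower to the higher of the two indices if the zero is on the left, and the other entry if the zero is on the right.
\end{enumerate}
\end{lemma}

\begin{proof}
By Lemma \ref{lem:compare} we may use $\nm$, and Lemma \ref{lem:model} shows that $T(\alpha)$ is bounded. Use a multivalued natural coordinate of $X$ centered at the zero, so that the model coordinate is $t$ times this one. Let $x$ and $x'$ be the entry and exit points. Let $\vartheta^-$ be the argument of $-\dot\alpha$ at $x$, and $\vartheta^+$ that of $\dot\alpha$ at $x'$. We take them within $\pi/2$ of $\arg x$ and $\arg x'$ respectively.

Choose the determination of $\arg x'$ reached from $\arg x$ by going counterclockwise around the zero. Since the cone angle is $2\pi+4\pi/d$,
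\begin{equation}\label{eq:turn}
\pi\leq\vartheta^+-\vartheta^-\leq\pi+4\pi/d .
\end{equation}
A straight arc attains the lower bound if the zero is on its left, and the upper bound if the zero is on its right.

The leading indices $l$ at $x$ and $l'$ at $x'$ can be chosen with
\[ |\psi_l-\vartheta^-|<\pi/d,\qquad|\psi_{l'}+\pi-\vartheta^+|<\pi/d . \]
By \eqref{eq:turn}, $l'-l\in\{0,1,2\}$. Let $m$ be the leading or second index at $x$, and let $m'$ be the leading or second index at $x'$. Then $-2\leq m'-m\leq4$. Both $|\arg x-\psi_m|$ and $|\arg x'-\psi_{m'}-\pi|$ are at most $\pi/2+2\pi/d$, and this is at most $\pi-\pi/d$ because $d\geq6$. So \eqref{eq:decay} and \eqref{eq:dualdecay} give
\[ E_m=e^{-t\langle p_m,x\rangle}V_m+O(e^{-ct})\ \text{ at }x,\qquad E^*_{m'}=e^{t\langle p_{m'},x'\rangle}W_{m'}+O(e^{-ct})\ \text{ at }x'. \]
The sections $V_m$ and $W_{m'}$ are flat, and $T(\alpha)$ is bounded. The relevant vectors of the adapted frames are $\epsilon_j^{m-l}E_m$ and $\epsilon_j^{m'-l'}E_{m'}$. By \eqref{eq:signs}, the corresponding entry of $T(\alpha)$ is therefore
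\begin{equation}\label{eq:entry}
\epsilon_j^{\,l'-l}\,|\Delta_j(m'-m)|\,\exp\Big(t\big(\langle p_{m'},x'\rangle-\langle p_m,x\rangle-\ell(\alpha)\big)\Big)+O(e^{-ct}).
\end{equation}
The sign $\epsilon_j^{l'-l}$ is common to the four entries. Removing it from the main terms defines $A$.

If $\alpha$ passes through the zero, it consists of two radii. The exponent then vanishes for $(m,m')=(l,l')$, and $A_{11}\geq\mu$ by \eqref{eq:signs}.

Now let $\alpha$ be straight. Parallel translation along $\alpha$ takes the weight $p_m$ to $p_m$ if the zero is on the left, and to $p_{m+2}$ if it is on the right. So the diagonal entries involve $\Delta_j(0)=1$ in the first case and $\Delta_j(2)=1$ in the second. The value $\Delta_j(1)$ occurs in the entry from the lower index to the higher in the first case, and in the opposite entry in the second.

It remains to evaluate the exponents. Work in a flat chart on the triangle spanned by $\alpha$ and the zero, and let $p,p'$ be the two weights in this chart. For any point $x_0$ of $\alpha$,
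\[ \langle p',x'\rangle-\langle p,x\rangle=\langle p,x_0-x\rangle+\langle p',x'-x_0\rangle+\langle p'-p,x_0\rangle . \]
For $p=p'$ this equals $\ell(\alpha)$ or $\ell(\alpha)-\eta\lambda$, which proves (i). In general it is at least $\ell(\alpha)-\eta\lambda-4|x_0|$, which proves (ii).
\end{proof}

\subsection{Transport along arcs}
Call a regular arc \textbf{admissible} if its length is at least $r$ and its endpoints are checkpoints.

\begin{proposition}[Nonnegative transport]\label{prop:transport}
There is $c_0>0$ with the following property. For every $L'>0$ there is $C$ such that, for large $t$ and every admissible arc $\alpha$ of length at most $L'$,
\[ T(\alpha)=\pm\begin{pmatrix}A&0\\0&0\end{pmatrix}+F,\qquad |F|\leq Ce^{-c_0t}, \]
where $A$ is a $2\times2$ matrix with entries in $[0,C]$ and $A_{11}\geq1/C$.

Suppose in addition that $\alpha$ is straight, with length $\lambda$ and gap $\eta$, and that it passes within $\varepsilon<r$ of a zero on each side. Then every entry of $A$ is at least $\mu e^{-t(\eta\lambda+4\varepsilon)}$.
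\end{proposition}

\begin{proof}
Cut $\alpha$ where it enters or leaves an $r$-disk. The number of pieces is bounded in terms of $L'$. Each crossing is preceded and followed by a piece of length at least $r$ outside the disks. By \eqref{eq:free}, only the upper left block of each crossing contributes to the product, up to $O(e^{-c_0t})$. So $A$ is the product of the nonnegative blocks from \eqref{eq:free} and Lemma \ref{lem:cross}. The exponential rates in those estimates do not depend on $L'$, so neither does $c_0$.

Each entry of a product of nonnegative matrices is at least any one term of its expansion. For a diagonal entry, use the diagonal entries of all factors. For an off-diagonal entry, switch index once, at the zero on the left or at the zero on the right as required. Lemma \ref{lem:cross} gives the stated bound.
\end{proof}

\subsection{Invariant cones}
Since $c_0$ does not depend on the length, we can make the positive entries much larger than the error. We choose constants in the following order.
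\begin{itemize}
\item Put $\varepsilon=\min(c_0/50,r/2)$. Take $L$ and $\eta_0$ from Lemma \ref{lem:recurrence}, and put $L_1=L+8r$.
\item Choose $0<\eta_1\leq\varepsilon/L_1$ so small that every direction with gap at most $\eta_1$ is within $\eta_0$ of a wall.
\item Decrease $\eta_1$ so that the finitely many saddle connections of length at most $L_1$ have gap greater than $\eta_1$.
\end{itemize}
Call an admissible straight arc \textbf{good} if it is of one of the following two types.
\begin{enumerate}[label=(\alph*)]
\item It has length $r$, consists of checkpoints, and has gap greater than $\eta_1$.
\item It has length at most $L_1$, has gap at most $\eta_1$, and passes within $\varepsilon$ of a zero on each side.
\end{enumerate}

\begin{lemma}[Good arcs are frequent]\label{lem:good}
On a geodesic made of saddle connections, every subarc of length $2L_1$ contains a good arc.
\end{lemma}

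\begin{proof}
The subarc contains either a whole saddle connection of length at most $L_1$, or a straight arc of length $L_1$. In both cases the piece found has length at least $6r$. If its gap exceeds $\eta_1$, it contains an arc of type (a). Otherwise it is a straight arc of length $L_1$. Apply Lemma \ref{lem:recurrence} to its middle part of length $L$, and extend this part by at most $4r$ at each end to reach checkpoints. The result has type (b).
\end{proof}

A \textbf{block} is an admissible subarc, of length between $4L_1$ and $5L_1$, of a geodesic made of saddle connections. Put $M=e^{c_0t/4}$. For $\nu>0$, define a compact convex set in an affine chart of $\mathbb{P}(\Lambda^j\R^d)$ by
\[ \Cone_\nu=\big\{[1:y]\ :\ y=(y_2,y_3,\dots),\ \ |y|\leq\nu M,\ \ y_2\geq-\nu/M\big\}. \]

\begin{proposition}[Blocks contract the cone]\label{prop:cone}
For all sufficiently large $t$, we have $T(\alpha)\,\Cone_1\subset\Cone_{1/2}$ for every block $\alpha$.
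\end{proposition}

\begin{proof}
Use Proposition \ref{prop:transport} with $L'=5L_1$. Fix $\nu>0$ and let $[1:y]\in\Cone_\nu$. For an admissible arc $\alpha$ of length at most $5L_1$,
\begin{equation}\label{eq:action}
\pm T(\alpha)(1,y)=(A_{11}+A_{12}y_2,\ A_{21}+A_{22}y_2,\ 0,\dots,0)+O(M^{-3}).
\end{equation}

\textbf{Arbitrary arcs.} For large $t$, the first coordinate in \eqref{eq:action} is at least $1/(2C)$. The second is at least $-2C\nu/M$, and the whole vector has norm at most $3C\nu M$. So $T(\alpha)\,\Cone_\nu\subset\Cone_{B\nu}$, where $B=6C^2$ does not depend on $\nu$ or $t$.

\textbf{Good arcs.} We claim that if $\alpha$ is good, then $T(\alpha)\,\Cone_\nu\subset\Cone_{\nu'}$ for any fixed $\nu'>0$, once $t$ is large. In type (a), \eqref{eq:free} shows that $A=\diag(1,A_{22})$ with $0\leq A_{22}\leq e^{-t\eta_1r}$. The claim then follows from \eqref{eq:action}.

In type (b), every entry of $A$ is at least $\mu e^{-5\varepsilon t}$, which exceeds $M^{-1/2}$ for large $t$. The negative contributions to the first two coordinates in \eqref{eq:action} are $O(M^{-1})$. So both coordinates are at least $\frac12M^{-1/2}(1+|y_2|)$, while the whole vector has norm $O(1+|y_2|)$. The image $[1:y']$ thus has $y_2'>0$ and $|y'|=O(M^{1/2})$. This proves the claim.

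\textbf{Conclusion.} Apply Lemma \ref{lem:good} to the middle part of a block. This writes the block as an admissible arc, followed by a good arc, followed by an admissible arc. For large $t$, the three transports map
\[ \Cone_1\longrightarrow\Cone_B\longrightarrow\Cone_{1/(2B)}\longrightarrow\Cone_{1/2}. \]
All the estimates are uniform in the arcs.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:B}]
Fix $t$ as in Proposition \ref{prop:cone}. The matrices $T(\alpha)$ of all blocks are bounded with bounded inverses. Their closure is a compact set of invertible matrices mapping $\Cone_1$ into $\Cone_{1/2}$, which lies in the interior of $\Cone_1$.

Let $o$ be a lift of a zero to the universal cover, and let $\gamma\in\Gamma$. The geodesic from $o$ to $\gamma o$ is made of saddle connections, and its length is comparable to $|\gamma|$. Cut it into consecutive blocks and two end pieces of bounded length, using a single adapted frame at each cut. The number of blocks is at least $c|\gamma|-C$. Up to a scalar and two factors from a compact set, the holonomy of $\gamma$ on $\Lambda^j\R^d$ is the product of the block matrices. Theorem \ref{thm:cone} now gives
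\[ \frac{\sigma_j}{\sigma_{j+1}}(\rho_t(\gamma))=\frac{\sigma_1}{\sigma_2}\big(\Lambda^j\rho_t(\gamma)\big)\geq C_t^{-1}e^{c_t|\gamma|}, \]
with $C_t,c_t>0$ independent of $\gamma$. So $\rho_t$ is $j$-Anosov. If $\gcd(\Theta,N)=1$, the hypothesis holds for every $j$, since $2\leq j+1<N$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A}]
Take $\Theta=n$ if $n$ is odd, and $\Theta=n-1$ if $n$ is even. Then $\Theta$ is odd, at least $3$, and prime to $N=2n+2$. The integers $a=\Theta-1$ and $b=2n-a$ are positive, even and distinct. Choose a generic $\beta$, and apply Theorem \ref{thm:B} and Proposition \ref{prop:basic}.
\end{proof}

\subsection{Connected components}
To prove Theorem \ref{thm:C}, we keep track of the common sign in \eqref{eq:entry}.

\begin{proof}[Proof of Theorem \ref{thm:C}]
Fix $\gamma\neq1$. For $t\geq t_0$, the eigenvalues of $\rho_t(\gamma)$ have distinct moduli $|\lambda_1|>\dots>|\lambda_d|$, so they are real. They depend continuously on $t$. Their signs can therefore be computed as $t\to\infty$.

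Represent $\gamma$ by a closed geodesic $\alpha$ made of saddle connections. This is possible because a closed geodesic missing the zeros can be pushed to the boundary of its flat cylinder. Decrease $r$ so that $\alpha$ enters an $r$-disk only to pass through its center, and base $\alpha$ at a checkpoint. Continue a natural coordinate and the sequence $(e_l)$ along $\alpha$, going counterclockwise around each zero.

At a zero, the argument of $\dot\alpha$ in the continued coordinate increases by $\vartheta^+-\vartheta^--\pi$. The total increase is $2\pi k/d$ for some integer $k$. The argument of $\beta(\dot\alpha)$ in a flat frame of $\I$ then increases by $\pi k$, so $\chi(\gamma)=(-1)^k$. For every $j$, the leading index increases by $k$ along $\alpha$. The continuation of $e_{l+k}$ returns as $\delta e_l$ with $\delta=\pm1$, and $\delta$ does not depend on $l$ because $e_{l+1}=Ue_l$.

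Multiply the matrices \eqref{eq:free} and \eqref{eq:entry} along $\alpha$. The gaps are now fixed and positive. In the adapted frame at the base point we get
\[ T(\alpha)=\delta^j\epsilon_j^{\,k}\,\diag(A_{11},0,\dots,0)+o(1), \]
with $A_{11}$ between two positive constants. Hence $\lambda_1\cdots\lambda_j$ has sign $\delta^j\epsilon_j^k$. This also holds for $j=0$ and $j=d$ with $\epsilon_0=\epsilon_d=1$, in agreement with the formula of Proposition \ref{prop:minors}. Therefore
\[ \mathrm{sign}\,\lambda_j=\delta\,(\epsilon_{j-1}\epsilon_j)^k,\qquad \epsilon_{j-1}\epsilon_j=-\,\mathrm{sign}\big(\sin(j\theta)\sin((j+1)\theta)\big). \]
If $k$ is even, all these signs equal $\delta$. If $k$ is odd, the sign is $\delta$ exactly where the sequence $\sin\theta,\dots,\sin((N-1)\theta)$ changes sign. As $0<\theta<\pi$ and $N\theta=\pi\Theta$, this happens $\Theta-1=a$ times.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:count}]
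For a Borel Anosov representation and $\gamma\neq1$, record the unordered pair formed by the numbers of positive and negative eigenvalues. The set of all pairs recorded is locally constant on the space of Borel Anosov representations. It is also unchanged by the operations in the statement.

For a Fuchsian representation composed with $\tau_d$, the only pair is $\{0,d\}$. If $\I$ is nontrivial, Theorem \ref{thm:C} shows that the pairs for $\rho_t$ are $\{0,d\}$ and $\{\Theta-1,N-\Theta-1\}$. Here $\Theta$ can be any integer prime to $N$ with $1<\Theta<N-1$. Up to $\Theta\leftrightarrow N-\Theta$, there are $\varphi(N)/2-1$ such integers. With the Hitchin case, this gives $\varphi(N)/2$ different sets.
\end{proof}

\begin{thebibliography}{GGM13}

\bibitem[Bar10]{Bar10} T. Barbot, \emph{Three-dimensional Anosov flag manifolds}, Geom. Topol. 14 (2010).

\bibitem[BD25]{BD25} S. Bronstein and C. Davalo, \emph{Anosov deformations of Barbot representations}, preprint (2025).

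\bibitem[BG09]{BG09} J. Bochi and N. Gourmelon, \emph{Some characterizations of domination}, Math. Z. 263 (2009).

\bibitem[BPS19]{BPS19} J. Bochi, R. Potrie and A. Sambarino, \emph{Anosov representations and dominated splittings}, J. Eur. Math. Soc. 21 (2019).

\bibitem[Can]{Can} R. Canary, \emph{Anosov representations: informal lecture notes}.

\bibitem[CL17]{CL17} B. Collier and Q. Li, \emph{Asymptotics of Higgs bundles in the Hitchin component}, Adv. Math. 307 (2017).

\bibitem[CT20]{CT20} R. Canary and K. Tsouvkas, \emph{Topological restrictions on Anosov representations}, J. Topol. 13 (2020).

\bibitem[Dav24]{Dav24} C. Davalo, \emph{Maximal and Borel Anosov representations into $\mathrm{Sp}(4,\R)$}, Adv. Math. 442 (2024).

\bibitem[DH26]{DH26} J. Dou\c{c}ot and A. Hohl, \emph{Combinatorics of the Fourier transform: Stokes data, Gale duality and frieze patterns}, arXiv:2608.17992.

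\bibitem[DW15]{DW15} D. Dumas and M. Wolf, \emph{Polynomial cubic differentials and convex polygons in the projective plane}, Geom. Funct. Anal. 25 (2015).

\bibitem[EM26]{EM26} P. Evans and A. Moriani, \emph{Polynomial maximal surfaces in $\mathbf{H}^{2,2}$ and spherical polygons}, arXiv preprint (October 2026).

\bibitem[Fil21]{Fil21} S. Filip, \emph{Uniformization of some weight 3 variations of Hodge structure, the Anosov property, and Lyapunov exponents}, preprint (2021).

\bibitem[GGM13]{GGM13} O. Garc\'ia-Prada, P. Gothen and I. Mundet i Riera, \emph{Higgs bundles and surface group representations in the real symplectic group}, J. Topol. 6 (2013).

\bibitem[GIL15]{GIL15} M. Guest, A. Its and C.-S. Lin, \emph{Isomonodromy aspects of the tt* equations of Cecotti and Vafa I. Stokes data}, Int. Math. Res. Not. (2015).

\bibitem[Hit92]{Hit92} N. Hitchin, \emph{Lie groups and Teichm\"uller space}, Topology 31 (1992).

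\bibitem[KLP18]{KLP18} M. Kapovich, B. Leeb and J. Porti, \emph{A Morse lemma for quasigeodesics in symmetric spaces and Euclidean buildings}, Geom. Topol. 22 (2018).

\bibitem[Lab06]{Lab06} F. Labourie, \emph{Anosov flows, surface groups and curves in projective space}, Invent. Math. 165 (2006).

\bibitem[LM23]{LM23} Q. Li and T. Mochizuki, \emph{Harmonic metrics of generically regular semisimple Higgs bundles on non-compact Riemann surfaces}, Tunis. J. Math. 5 (2023), arXiv:2210.08215.

\bibitem[LTW22]{LTW22} J. Loftin, A. Tamburelli and M. Wolf, \emph{Limits of cubic differentials and buildings}, preprint (2022).

\bibitem[Ma26]{Ma26} W. Ma, \emph{Holonomy asymptotics along quartic differential rays}, arXiv:2608.04729.

\bibitem[Moc14]{Moc14} T. Mochizuki, \emph{Harmonic bundles and Toda lattices with opposite sign II}, Comm. Math. Phys. 328 (2014).

\bibitem[MS23]{MS23} T. Mochizuki and Sz. Szab\'o, \emph{Asymptotic behaviour of large-scale solutions of Hitchin's equations in higher rank}, arXiv:2303.04913.

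\bibitem[MT02]{MT02} H. Masur and S. Tabachnikov, \emph{Rational billiards and flat structures}, Handbook of Dynamical Systems 1A, North-Holland, 2002.

\bibitem[Sib75]{Sib75} Y. Sibuya, \emph{Global theory of a second order linear ordinary differential equation with a polynomial coefficient}, North-Holland, 1975.

\bibitem[Sim88]{Sim88} C. Simpson, \emph{Constructing variations of Hodge structure using Yang--Mills theory and applications to uniformization}, J. Amer. Math. Soc. 1 (1988).

\bibitem[YZ26]{YZ26} Z. Yao and J. Zhang, \emph{Non-Hitchin Borel Anosov representations from surface groups to $\mathrm{SL}(3k,\R)$}, preprint. Cited from memory; no proof here depends on it.

\bibitem[Zha24]{Zha24} J. Zhang, \emph{Non-maximal Anosov representations from surface groups to $\mathrm{SO}_0(2,3)$}, preprint (2024).

\end{thebibliography}

\end{document}
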